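\documentclass[11pt,leqno]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm,hyperref}
\usepackage[T1]{fontenc}

\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Gal}{Gal}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\BB}{\mathbb B}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
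\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[A local construction of supersingular representations]{A local construction of supersingular representations of split $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

Let $G$ be a split simple simply connected group over a finite extension $F$ of $\Qp$. We show that the modulo $p$ cohomology of the space of degree one quasi-maps from the Fargues--Fontaine curve to a partial flag variety is an admissible representation. When $F\neq\Qp$, this gives a purely local construction of infinitely many irreducible admissible supersingular representations of $G$, in every type, with an explicit bound on their Gelfand--Kirillov dimension.

\section{Introduction}

In all that follows, $F$ is an extension of $\Qp$ of finite degree $f$, with ring of integers $O_F$, uniformizer $\varpi$ and residue field $\mathbb F_q$. We fix a split, almost simple, simply connected $F$-group $\mathbf G$ and write $G=\mathbf G(F)$, and likewise for subgroups. Representations are smooth, with coefficients in an algebraic closure $k$ of $\Fp$ unless otherwise stated. The prime $p$ is arbitrary.

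\bigskip
The classification of \cite{AHHV} describes the irreducible admissible representations of $G$ in terms of the supersingular (equivalently, supercuspidal) representations of its Levi subgroups. These have been obtained in three ways.

- For $GL(2,\Qp)$ and $SL(2,\Qp)$ there is a complete list \cite{Breuil}, \cite{Abd}.

- In semisimple rank $1$ one uses coefficient systems on the tree and injective envelopes \cite{Pas}, \cite{BP}, \cite{HKV}.

- In any rank, Vign\'eras \cite{Vig} found supersingular subquotients in the space of functions on $\Gamma\backslash G$, for suitable cocompact lattices $\Gamma$. The remaining groups were treated in \cite{HKV}.

The third method is global, and does not say which representations one gets. In higher rank, local methods have so far led to non-admissible representations \cite{GLS}, \cite{Koz}, \cite{FLLMR}. To my knowledge, the literature contains no local construction of an admissible supersingular representation of a simple group of rank at least $2$. This paper gives one.

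\bigskip
Choose a long simple root $\alpha$ (all roots are long in types $A,D,E$). Let $V$ be the corresponding fundamental representation, $\mathbf G/\mathbf P\subset\mathbb P(V)$ the closed orbit, and $\cV\subset V$ the affine cone over it. Let $X_S$ be the Fargues--Fontaine curve of $F$ over a perfectoid space $S/\mathbb F_q$. We put
$$Y(S)=\Big\{x\in V\otimes_F H^0(X_S,\cO(1))\ \Big|\
\begin{array}{l}x \text{ satisfies the homogeneous equations of }\cV,\\ x\neq 0\text{ at every geometric point of }S\end{array}\Big\}.$$
The group $G\times F^\times$ acts on the diamond $Y$, and $\varpi\in F^\times$ acts as the $q$-Frobenius. For $a\in k^\times$, let $\cL_a$ be the rank one $k$-local system, pulled back from $\mathbb F_q$, on whose cohomology $\varpi$ acts by $a$. Put $d=\dim\mathbf G/\mathbf P$, and let $m-1$ be the dimension of the variety of lines through a point of $\mathbf G/\mathbf P$.

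\begin{theorem}\label{thm adm}
For all $a\in k^\times$, the representation $H^i(Y,\cL_a)$ of $G\times O_F^\times$ is admissible. It vanishes for $i>m+1$, and its Gelfand--Kirillov dimension is at most $f(d+1)+i$.
\end{theorem}

On an irreducible subquotient, $O_F^\times$ acts by a character. Hence such a subquotient is an irreducible admissible representation of $G$.

\begin{theorem}\label{thm main}
Assume $F\neq\Qp$, and take $\alpha$ as in the table below. For all but finitely many $a\in k^\times$, the representation $\bigoplus_iH^i(Y,\cL_a)$ has an irreducible admissible supersingular subquotient $\tau_a$. One can choose the $\tau_a$ so that each isomorphism class of representations of $G$ occurs for only finitely many $a$.
\end{theorem}

$$\begin{array}{c|ccccccccc}
\text{type}&A_\ell&B_\ell\,(\ell\geq3)&C_\ell\,(\ell\geq 2)&D_\ell\,(\ell\geq4)&E_6&E_7&E_8&F_4&G_2\\ \hline
\alpha&\alpha_1&\alpha_1&\alpha_\ell&\alpha_1&\alpha_1&\alpha_7&\alpha_8&\alpha_1&\alpha_2\\
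d&\ell&2\ell-1&\ell(\ell+1)/2&2\ell-2&16&27&57&15&5\\
m&\ell&2\ell-2&\ell&2\ell-3&11&17&28&7&2
\end{array}$$
The numbering of the roots is that of Bourbaki.

\begin{corollary}
If $F\neq\Qp$, then $G$ has infinitely many irreducible admissible supersingular representations of Gelfand--Kirillov dimension at most $f(d+1)+m+1$.
\end{corollary}

In types $A,B,D$ this bound is linear in the rank, while the dimension of a principal series is quadratic. For $E_8$ the bound is $58f+29$, against $120f$. The link between small representations and supersingularity was first noticed in \cite{Vig}, for the Hecke modules of minimal representations.

\bigskip
Here is how the proofs go. The diamond $Y$ is covered by charts, each a torsor over a classical cone $\cC$ of dimension $m$, under a solvable subgroup which depends on the chart (Prop.~\ref{prop chart}). On $\cC$, restriction to a relatively compact open subset has finite image in modulo $p$ cohomology (Prop.~\ref{prop fin}). To glue these statements we must replace the solvable subgroups by one open subgroup $K$, and $K$ does not act on $\cC$. This is the main difficulty. We show that all cohomology classes of a quasi-compact part of $\cC$ are already defined modulo a fixed power of $p$ (Prop.~\ref{prop cont}). They are therefore invariant under small motions, and a Leray--Hirsch argument gives the passage to $K$.

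For Thm.~\ref{thm main} we compute part of the derived ordinary parts of $R\Gamma(Y,\cL_a)$, for two opposite maximal parabolic subgroups. By induction on the rank they contain a supersingular representation of the Levi subgroup, but only in degrees larger than $m+1$. Non-supersingular constituents cannot account for this.

\bigskip
Several ideas come from earlier work. Quasi-maps and their charts (Zastava spaces) belong to the theory of geometric Eisenstein series \cite{BG}, \cite{BFGM}, developed on the Fargues--Fontaine curve with coefficients prime to $p$ in \cite{Ham}, \cite{HHS}. The model for Thm.~\ref{thm adm} is Scholze's admissibility theorem for the Lubin--Tate tower \cite{ScholzeLT}, where the base is a proper rigid space. Prop.~\ref{prop cont} is in the spirit of Berkovich's continuity theorem \cite{Ber2} and of Deligne's close local fields \cite{Del}. Spaces of sections on the curve appear in other roles in modulo $p$ representation theory in \cite{BHHMS} and \cite{Yi}.

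Some cases remain. Thm.~\ref{thm main} is false for $SL(2,\Qp)$, which has finitely many supersingular representations \cite{Abd}, and I do not decide it for the other groups over $\Qp$. Non-split groups and quasi-maps of higher degree are not treated. I do not determine the complete list of constituents of $H^i(Y,\cL_a)$.

\section{Charts}\label{S chart}

This section describes $Y$ locally. We use the language of diamonds \cite{ECD}, and identify a rigid space with its diamond. Let $F_\infty$ be the completed Lubin--Tate extension of $F$ attached to $\varpi$.

\begin{fact}\label{fact FF}\cite[\S II.2]{FS}

- a) $H^0(X_S,\cO)$ is the ring of continuous maps $|S|\to F$, and $H^1(X_S,\cO)$ vanishes pro-\'etale locally on $S$.

- b) The functor $S\mapsto H^0(X_S,\cO(1))$ is $\Spd\mathbb F_q[[T^{1/p^\infty}]]$, and the complement of $0$ is $\Spd F_\infty$. On it $O_F^\times$ acts as $\Gal(F_\infty/F)$, and $\varpi$ as the $q$-Frobenius. The divisor of a nowhere zero section is the corresponding untilt $S^\sharp$, along which $\cO(1)$ has a canonical trivialization.

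- c) The vanishing of a section of a vector bundle on $X_S$ is a closed condition on $S$.
\end{fact}

By b), the non-zero sections of $V\otimes\cO(1)$ form a quasi-compact and quasi-separated (qcqs) perfectoid space of characteristic $p$. By c), $Y$ is closed in it, hence is a spatial diamond.

Fix a split maximal torus $\mathbf T\subset\mathbf P$. Let $\omega$ be the highest weight of $V$, with highest weight vector $v_0$. Let $\mathbf L\supset\mathbf T$ be the Levi subgroup of $\mathbf P$, and $\mathbf L\mathbf U$ the opposite parabolic subgroup. The coefficient of $-\alpha$ defines gradings
$$\mathfrak u=\Lie\mathbf U=\bigoplus_{j\geq1}\mathfrak u_j,\qquad V=\bigoplus_{j\geq0}V_j,\qquad V_0=Fv_0 .$$
We identify $\mathfrak u_1$ with $V_1$ by $c\mapsto cv_0$, and write $x=x_0v_0+x_1+\cdots$ for $x\in V$. The map $u\mapsto uv_0$ is an isomorphism from $\mathbf U$ onto $\cV\cap\{x_0=1\}$.

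Let $e\in\mathfrak u_1$ be a Chevalley root vector for $-\alpha$. It is a highest weight vector of the irreducible $\mathbf L$-module $\mathfrak u_1$. So $\cC=\mathbf Le\cup\{0\}$ is a closed cone, defined over $\mathbb Q$ and smooth outside $0$. Its dimension is $m$. We have $e^2v_0=0$, and $(\operatorname{ad}e)^2$ has image $Fe$ because $\alpha$ is long. Using the grading we get
\begin{equation}\label{eq cone}
c^2v_0=0,\qquad [c,[c,\Lie\mathbf L]]=0\qquad\text{for }c\in\cC.
\end{equation}

\begin{lemma}\label{lem dvr}
Let $B\supset F$ be a complete discrete valuation ring with uniformizer $t$ and algebraically closed residue field. Let $u\in\mathbf U(B[1/t])$ be such that $x=t\,uv_0$ lies in $V\otimes B$. Then $c=x_1\bmod t$ lies in $\cC$, and the coset $\mathbf U(B)u$ depends only on $c$.
\end{lemma}

\begin{proof}
If $t$ divides $x$, then $u\in\mathbf U(B)$ and $c=0$. Suppose that it does not. Then $x$ is a $B$-point of $\mathbf G/\mathbf P$ with $x_0=t$. So at its closed point, $x_0$ vanishes and has non-zero differential. The same holds at the $\mathbf T$-fixed point in the $\mathbf L\mathbf U$-orbit of this closed point, say of weight $w\omega$. Therefore $\gamma=\omega-w\omega$ is a root, and $|w\omega|=|\omega|$ gives $\langle\omega,\gamma^\vee\rangle=1$. As $\alpha$ is long, $\gamma$ is long and $-\gamma$ is a weight of $\mathfrak u_1$. So $\gamma$ is conjugate to $\alpha$ under the Weyl group of $\mathbf L$, and the orbit is that of $ev_0$, which has codimension one.

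The line through $v_0$ and $ev_0$ is transversal to this orbit. By Hensel's lemma, $x=n(tv_0+\tilde cv_0)$ with $n\in\mathbf U(B)$ and $\tilde c\in\cC(B)$ non-zero modulo $t$. Thus $\tilde c$ lifts $c$, we have $c\neq0$, and $u=n\exp(\tilde c/t)$ by \eqref{eq cone}. Any other lift of $c$ to $\cC(B)$ is $\tilde c'=l\tilde c$, with $l=\exp(-t\xi)$ and $\xi\in\Lie\mathbf L\otimes B$. By \eqref{eq cone},
$$\exp(\tilde c'/t)\exp(-\tilde c/t)=l\,\exp(t\xi+[\tilde c,\xi]),$$
which has coefficients in $B$.
\end{proof}

Let $Z\subset Y$ be the open subset where $x_0\neq0$. Its translates by the Weyl group cover $Y$. For $x\in Z(S)$, the section $x_0$ defines an untilt $S^\sharp$ over $F_\infty$, and $x=x_0\,uv_0$ for a unique meromorphic map $u$ from $X_S$ to $\mathbf U$, regular outside $S^\sharp$. Put $c(x)=x_1|_{S^\sharp}$.

\begin{proposition}\label{prop chart}
Let $\mathbf U'\subset\mathbf U$ be a subgroup normalized by $\mathbf T$, with Lie algebra $\mathfrak u'$. Let $Z'\subset Z$ be the locus where $u$ takes values in $\mathbf U'$. Then $x\mapsto(x_0,c(x))$ makes $Z'$ a $U'$-torsor over $(\cC\cap\mathfrak u')_{F_\infty}$.
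\end{proposition}

\begin{proof}
Perfectoid spaces are reduced. So equations on $S^\sharp$, and the regularity of a meromorphic function along $S^\sharp$, can be tested at geometric points. There we apply Lemma \ref{lem dvr} with $B=B_{dR}^+$ and $t=x_0$. It shows that $c(x)\in\cC\cap\mathfrak u'$. It also shows that if $x,x'$ have the same image, then $u'u^{-1}$ is regular on $X_S$. By Fact \ref{fact FF} a), it is then a continuous map $|S|\to U'$.

It remains to lift a point $(x_0,c)$ locally for the v-topology. A resolution of singularities of $(\cC\cap\mathfrak u')_{\rm red}$ is a v-cover. Hence we may suppose that $c$ lifts to a point $\tilde c$ of $\cC\cap\mathfrak u'$ over $B_{dR}^+(S^\sharp)$. By Fact \ref{fact FF} a) and d\'evissage in $\mathbf U'$, locally on $S$ the coset $\mathbf U'(B_{dR}^+)\exp(\tilde c/x_0)$ contains a meromorphic map $u$ which is regular outside $S^\sharp$. By \eqref{eq cone}, $x=x_0\,uv_0$ is the required lift.
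\end{proof}

Let $\tilde G$ be the group of $F$-points of the subgroup of $GL(V)$ generated by the image of $\mathbf G$ and the scalars. It acts on $Y$, and $G\times F^\times\to\tilde G$ is a local isomorphism. For $s\in O_F^\times$, let $\nu(s)\in\tilde G$ act on $V_j$ by $s^{1-j}$. It multiplies $x_0$ by $s$ and fixes $x_1$. Therefore
\begin{equation}\label{eq torsor}
Z\to\cC_F\ \text{ is a torsor under the closed subgroup }\ A=U\rtimes\nu(O_F^\times)\ \text{ of }\tilde G .
\end{equation}
The dimension of $A$ over $\Qp$ is $f(d+1)$.

\begin{corollary}\label{cor van}
$H^i(Y,\cF)=0$ for $i>m+1$ and any \'etale sheaf $\cF$ of $\Fp$-vector spaces.
\end{corollary}

\begin{proof}
The residue fields of $Y$ have characteristic $p$, hence $p$-cohomological dimension at most $1$. So the direct image of $\cF$ on $|Y|$ is concentrated in degrees $0$ and $1$. By \eqref{eq torsor} the spectral space $|Y|$ has Krull dimension at most $m$. Its cohomological dimension is then at most $m$ \cite{Schei}.
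\end{proof}

\section{Finiteness of restriction maps}\label{S fin}

In \S\ref{S fin}--\S\ref{S GK}, cohomology has coefficients in $\Fp$. If a compact $p$-adic Lie group $K$ acts on a spatial diamond $W$, we write $H^*_K(W)$ for the cohomology of $[W/K]$. It is the $K$-cohomology of the complex of smooth representations $R\Gamma(W)$. We often use the following remark.

\smallskip
$(*)$ \emph{Consider vector spaces with filtrations of length $n$, and filtered maps between them having finite image on the graded pieces. A composite of $n$ such maps has finite image.}
\smallskip

Let $\Sigma$ be either $Y$, or a quasi-separated analytic adic space in which quasi-compact open subsets have quasi-compact closure. The maximal points of $\Sigma$ form a locally compact Hausdorff quotient $|\Sigma|^h$ of $|\Sigma|$. For quasi-compact open subsets, $W'\Subset W$ means $\overline{W'}\subset W$. In that case there is $W''$ with $W'\Subset W''\Subset W$. Let a $p$-adic Lie group, possibly trivial, act continuously on $\Sigma$. Each quasi-compact open subset has an open stabilizer.

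\begin{definition}
A pair $W'\subset W$ of quasi-compact open subsets is \emph{finite in degree $i$} if $H^i_K(W)\to H^i_K(W')$ has finite image for all sufficiently small open subgroups $K$. It is \emph{finite} if this holds for each $i$.
\end{definition}

The next lemma is Wilder's classical argument \cite[II.17]{Bredon}.

\begin{lemma}\label{lem local}
Suppose that for each maximal point $y$ and each $W\supset\overline{\{y\}}$, there is a finite pair $W'\subset W$ with $W'\supset\overline{\{y\}}$. Then every pair $W'\Subset W$ is finite.
\end{lemma}

\begin{proof}
We use induction on the degree $i$. Fix $W$. Call $W_1$ good if $W_1\Subset W_1'\subset W$ for some $W_1'$ such that $W'_1\subset W$ is finite in degree $i$. The closure of $W'$ is covered by finitely many good subsets. So it suffices to prove that the union of two good subsets $W_1,W_2$ is good.

Choose $W_j\Subset W_j''\Subset W_j'$. The classes in $H^i_K(W)$ which vanish on $W_1'$ and on $W_2'$ form a subgroup of finite index. By Mayer--Vietoris, their restrictions to $W_1'\cup W_2'$ come from $H^{i-1}_K(W_1'\cap W_2')$. By induction this group has finite image in $H^{i-1}_K(W_1''\cap W_2'')$. Hence $W_1''\cup W_2''\subset W$ is finite in degree $i$.
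\end{proof}

\begin{lemma}\label{lem hom}
Let $S$ be a spatial diamond over $\Qp$ and $\mathbb D$ the closed disc of radius $|p|^{-3}$. The sections $0$ and $1$ induce the same map $H^*(S\times_{\Qp}\mathbb D)\to H^*(S)$.
\end{lemma}

\begin{proof}
Over a geometric point $\Spa(C,C^+)$, a closed disc has the same cohomology as $\operatorname{Spec}C\langle T\rangle$ \cite[\S3.2]{Huber}. This is also the cohomology of the generic fibre of the $p$-henselization of $O_C[T]$ \cite{Fuj}, a limit of affine curves. So it vanishes in degrees $\geq2$. In degree $1$ it consists of the Kummer classes of the units $1+g$ with $g(0)=0$ and $|g|<1$. These become $p$-th powers when the radius is multiplied by $|p|^3$.

Thus the cone of the map from $\Fp$ to its derived direct image under $S\times\mathbb D\to S$ is a single sheaf in degree $1$, killed by restriction to the unit disc. So the restriction of any class to the unit disc comes from $S$.
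\end{proof}

We need a form of the method of Tate and Sen; compare \cite{AB}. For $j\geq2$, put $\Gamma(j)=p^j\Zp^n\rtimes(1+p^j\Zp)$. Let $R_0$ be a Banach $\Fp$-algebra with a power-multiplicative norm, and $R$ its completed perfection. Let $T_0,\dots,T_n$ and $t=T_0-1$ be units of $R_0$, with $|T_i^{\pm1}|=1$ and $|t|=|t^{-1}|^{-1}<1$. We assume:

(i) $R=\widehat\bigoplus\, R_0T^\lambda$ as a Banach module, where $\lambda$ runs through $(\mathbb Z[1/p]\cap[0,1))^{n+1}$;

(ii) some $\Gamma(j_0)$ acts isometrically on $R$, preserving $R_0$, and $(b_1,\dots,b_n;b_0)$ sends $T_0$ to $T_0^{b_0}$ and $T_i$ to $T_0^{b_i}T_i$;

(iii) for $\gamma\in\Gamma(j)$, the norm of $\gamma-1$ on $R_0$ is $O(|t|^{p^j})$.

Let $\Gamma\subset\Gamma(j_0)$ be open. A finite free resolution of $\Fp$ over $\Fp[[\Gamma]]$ gives a complex $C^\bullet(\Gamma,R)$ whose terms are finite powers of $R$. By Artin--Schreier theory, $H^*_\Gamma(\Spa R)$ is computed by the total complex of
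\begin{equation}\label{eq herr}
C^\bullet(\Gamma,R)\xrightarrow{\ \varphi-1\ }C^\bullet(\Gamma,R),\qquad\varphi(g)=g^p.
\end{equation}

\begin{lemma}\label{lem TS}
There is a constant $\kappa$, depending only on $\Gamma$, $|t|$ and the constants in {\rm(i)} and {\rm(iii)}, such that every cohomology class of \eqref{eq herr} is represented by a cocycle with entries in $R_0$ of norm at most $\kappa$.
\end{lemma}

\begin{proof}
Give $R$ the supremum norm of the coefficients in (i). Let $R_s$ be the sum of the $R_0T^\lambda$ for $\lambda$ of order $p^s$ modulo $\mathbb Z^{n+1}$. It is $\Gamma$-stable. Put $R'=\widehat\bigoplus_{s\geq1}R_s$.

Fix a large integer $h$, and let $\lambda$ have order $p^s$ with $s\geq1$. For $\gamma\in\Gamma(s+h)$ we have $\gamma T^\lambda=T_0^{p^h\epsilon(\gamma)}T^\lambda$ with $\epsilon(\gamma)\in\Zp$. Moreover $\epsilon(\gamma)$ is a unit for one of the $n+1$ standard generators. By (iii), $\gamma-1$ acts on $R_0T^\lambda$ as $\bar\epsilon(\gamma)t^{p^h}$, up to an operator of norm at most $|t|^{p^h+1}$.

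The group $\Gamma(s+h)$ has a resolution whose leading term is the Koszul complex \cite[V.2.1--2.2]{Laz}. The corresponding differential for $R_0T^\lambda$ is $t^{p^h}(\partial_0+\partial_1)$, where $\partial_0$ is the Koszul differential of a non-zero vector of $\Fp^{n+1}$ and $\|\partial_1\|\leq|t|$. As $\partial_0$ has a contracting homotopy, successive approximation shows that every cocycle $g$ is the coboundary of a cochain of norm at most $|t|^{-p^h}|g|$. Apply the Hochschild--Serre spectral sequence of $\Gamma(s+h)\lhd\Gamma$ to the balls of $R_s$. We obtain the same statement for $C^\bullet(\Gamma,R_s)$, with a constant independent of $s$, hence for $C^\bullet(\Gamma,R')$.

Now $\varphi$ is bijective on $R$ and trivial on the cohomology of \eqref{eq herr}. So each class has a representative $(g_1,g_2)$ of bounded norm, with $\partial g_1=0$ and $(\varphi-1)g_1=\partial g_2$. Subtracting a bounded coboundary removes the $R'$-component of $g_1$. The $R'$-component of $g_2$ is then a cocycle, and we remove it in the same way.
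\end{proof}

\begin{proposition}\label{prop fin}
Let $F'/\Qp$ be finite, and let $W'\Subset W$ be quasi-compact open subsets of $\cC_{F'}$. Then $H^i(W)\to H^i(W')$ has finite image for all $i$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem local} the question is local. At the vertex, scalar multiplication and Lemma \ref{lem hom} show that the restriction to a small ball factors through the finite group $H^i(F',\Fp)$.

Any other maximal point has a neighbourhood which is open in the polydisc $D=\{|T_i-1|<1\}$ of dimension $m$ over $F'$. Let $D_\infty\to D$ be obtained by adjoining the $p$-power roots of unity and of the $T_i$. Its tilt is the perfection of the same polydisc over a finite separable extension $E$ of $\Fp((t))$. Let $W_0'\Subset W_0$ be rational subsets of the latter. Lemma \ref{lem TS} applies to $R_0=\cO(W_0)$: (i) holds because $T_0,\dots,T_m$ is a $p$-basis, and (ii), (iii) hold because $W_0$ is \'etale over the torus over $\Fp((t))$.

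The field $E$ is locally compact and $\cO(W_0)\to\cO(W_0')$ is a compact operator. So a bounded subset of $\cO(W_0)$ has finite image modulo the topologically nilpotent elements of $\cO(W_0')$. A cocycle of \eqref{eq herr} with topologically nilpotent entries is a coboundary, since $\varphi-1$ is bijective on such elements. Hence the pair $W_0'\subset W_0$ of $D_\infty$ is finite, for the action of $\Gal(D_\infty/D)$.

By Lemma \ref{lem local}, all relatively compact pairs of $D_\infty$ are finite. Given $W'\Subset W$ in $D$, subdivide it into $i+1$ relatively compact inclusions. Choose a normal open subgroup of $\Gal(D_\infty/D)$ which is small enough for all of them in degrees $\leq i$. The Hochschild--Serre spectral sequence and $(*)$ finish the proof.
\end{proof}

\section{Cohomology classes are defined modulo a power of $p$}\label{S cont}

In this section, products without subscript are taken over $\Spd\Fp$, and the cohomology of a small v-sheaf is its v-cohomology. For locally spatial diamonds it agrees with \'etale cohomology \cite[\S14]{ECD}.

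Let $\BB$ be the closed unit ball of $\cC_{\Qp}$ for a Chevalley basis. A point of $\BB$ over $\Spa(R,R^+)$ is an untilt $R^\sharp$ together with $c\in\cC(R^\sharp)$ with coordinates in $R^{\sharp+}$. For $n\geq2$, we say that two points $(R^\sharp_1,c_1)$, $(R_2^\sharp,c_2)$ are \emph{congruent modulo $p^n$} if

- the two maps $W(R^+)\to R_i^{\sharp+}/p^n$ have the same kernel, and

- $c_1$ and $c_2$ have the same image in the common quotient.

This is an equivalence relation $\cR_n\subset\BB\times\BB$. Let $\xi_2$ generate the kernel of $\theta_2:W(R^+)\to R_2^{\sharp+}$, and let $\tilde c_2$ lift the coordinates of $c_2$ to $W(R^+)$. The relation is given by $|\theta_1(\xi_2)|\leq|p^n|$ and $|\theta_1(\tilde c_2)-c_1|\leq|p^n|$. Hence $\cR_n$ is open, its projections to $\BB$ are qcqs, and $\bigcap_n\cR_n$ is the diagonal. We have to let the untilt vary, because $\tilde G$ moves the section $x_0$.

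Let $\Sigma\to\BB$ be \'etale, quasi-compact and separated. The inverse image of $\cR_n$ in $\Sigma\times\Sigma$ is \'etale over $\Sigma\times_\BB\cR_n$. In the limit over $n$ it has the diagonal section. By \cite[Prop.~11.23]{ECD}, for large $n$ this section extends to $\Sigma\times_\BB\cR_n$, and its image is an open equivalence relation on $\Sigma$. We denote it again by $\cR_n$. Its classes map isomorphically onto classes in $\BB$.

\begin{proposition}\label{prop cont}
For each large $n$ there is $n'\geq n$ with the following property. For every $\cR_n$-saturated quasi-compact open subset $\Sigma'\subset\Sigma$, the map $H^*(\Sigma'/\cR_{n'})\to H^*(\Sigma')$ is surjective.
\end{proposition}

We deduce it from a formal lemma.

\begin{lemma}\label{lem tower}
Let $(q_n:S_n\to S_n')_n$ be an inverse system of surjective maps of small v-sheaves, representable in spatial diamonds. Suppose that for all $n,i$ there is $n'$ such that, over any geometric point of $S'_{n'}$, the map from the fibre of $q_{n'}$ to the fibre of $q_n$ kills reduced cohomology in degree $i$. Then for all $n,i$ there is $n''$ such that the image of $H^i(S_n)$ in $H^i(S_{n''})$ comes from $H^i(S'_{n''})$. The integer $n''$ depends only on $n$, $i$ and the function $(n,i)\mapsto n'$.
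\end{lemma}

\begin{proof}
Let $Q_n$ be the cone of $\Fp\to Rq_{n*}\Fp$. Over a strictly totally disconnected base, a class which vanishes on every geometric fibre vanishes locally \cite[Prop.~14.9]{ECD}. So the transition maps eventually kill each cohomology sheaf of $Q_n$. A composite of $i+1$ such maps kills $\tau_{\leq i}Q_n$, hence kills $H^i(S_n',Q_n)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop cont}]
The cohomology of $\Sigma'$ vanishes above degree $2m+2$. Apply Lemma \ref{lem tower} to $\Sigma'\to\Sigma'/\cR_n$. We must show that the $\cR_n$-classes of a geometric point of $\BB$ form a \emph{uniformly acyclic} system: for all $n,i$, reduced cohomology in degree $i$ dies at a level $n'$ independent of the point.

\smallskip
\emph{Step 1: only the untilt varies.} Fix a point $\Spa(C,C^+)\to\Spd\Qp$. Lift it to the cyclotomic tower, that is, to an element $t_0\in C$ with $0<|t_0|<1$. Then $\Spa(C,C^+)\times\Spd\Qp$ is the quotient by $\Zp^\times$ of the punctured perfectoid open disc with coordinate $t$. Let $\Theta_n$ be the open subset of untilts congruent modulo $p^n$ to the given one. Put $D_n=\{|t-t_0|\leq|t_0|^{p^n}\}$ and $\Gamma(n)=1+p^n\Zp$.

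The $\Theta_n$ and the $D_n/\Gamma(n)$ are two decreasing sequences of quasi-compact open subsets with the same intersection. Both are defined over $\Fp((t_0^{1/p^\infty}))$. So they are cofinal, uniformly in the point.

Apply Lemma \ref{lem TS} to $R_0=C\langle(t-t_0)/t_0^{p^n}\rangle$ and $\Gamma(n)$, with no variable other than $T_0$. The constant $\kappa$ is a fixed power of $|t_0|$. For $n'$ large, independent of the point, any element of $R_0$ of norm at most $\kappa$ becomes on $D_{n'}$ the sum of a constant and a topologically nilpotent element. It is then in the image of $\varphi-1$. So classes of degree $2$ die on $D_{n'}/\Gamma(n')$. Classes of degree $1$ come there from $\operatorname{Hom}(\Gamma(n'),\Fp)$, and die at the next level. There is no other reduced cohomology. Thus $(\Theta_n)$ is uniformly acyclic.

\smallskip
\emph{Step 2: only $c$ varies.} Let $(C,C^+)$ be a geometric point over $\Qp$ and $c\in\BB(C,C^+)$. Let $\BB_n(c)\subset\cC_{(C,C^+)}$ be the ball of centre $c$ and radius $|p|^n$. If $|c|\leq|p|^{n+3}$, then $\BB_n(c)=\BB_n(0)$ and $\BB_{n+3}(c)=\BB_{n+3}(0)$. Scalar multiplication and Lemma \ref{lem hom} show that restriction kills reduced cohomology.

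Suppose $|c|>|p|^{n+3}$. The projectivization of $\cC$ is a flag variety of $\mathbf L$, so
\begin{equation}\label{eq lift}
c=\lambda\,le\qquad\text{with }\lambda\in C^+,\ l\in\mathbf L(C^+).
\end{equation}
The automorphism $(\lambda l)^{-1}$ sends $\BB_{n'}(c)$ into $\BB_{n'-n-3}(e)$, and $\BB_n(c)$ onto a set containing $\BB_n(e)$. As $\cC$ is smooth at $e$, for large $n'$ the ball $\BB_{n'-n-3}(e)$ lies in a polydisc whose dilation by $|p|^{-3}$ lies in $\BB_n(e)$. Lemma \ref{lem hom} applies again. Thus $(\BB_n(c))$ is uniformly acyclic.

\smallskip
\emph{Step 3.} The $\cR_n$-class of a geometric point maps to $\Theta_n$. Write $c$ as in \eqref{eq lift}, which is possible for any $c$. Over another untilt in $\Theta_n$, we can lift $\lambda$ and $l$ modulo $p^n$, since the Chevalley model of $\mathbf L$ is smooth. So this map is surjective, and its geometric fibres are balls as in Step 2. By Lemma \ref{lem tower}, any cohomology class comes, at a uniform level, from some $\Theta_{n''}$. We conclude by Step 1.
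\end{proof}

\section{Admissibility}\label{S adm}

This section proves the first assertion of Thm.~\ref{thm adm}. The local system $\cL_a$ becomes trivial over an extension $\mathbb F_{q'}/\mathbb F_q$ of degree prime to $p$. So $H^i(Y,\cL_a)$ is a direct summand of $H^i(Y_{\mathbb F_{q'}},\Fp)\otimes k$. In \S\ref{S adm} and \S\ref{S GK} we replace $Y$ and $Z$ by their base changes to $\mathbb F_{q'}$. Then $Z$ is an $A$-torsor over $\cC_{F'}$, with $F'/F$ unramified.

Let $\mathfrak g\subset\Lie\tilde G$ be the $\Zp$-lattice of elements preserving a fixed lattice of $V$, and put $\mathfrak a=\mathfrak g\cap\Lie A$. For $r\geq s$ and $s$ large, define
$$A_s=\exp(p^s\mathfrak a),\qquad K(s,r)=\exp(p^s\mathfrak a+p^r\mathfrak g).$$
These are uniform pro-$p$ groups, and $\bigcap_rK(s,r)=A_s$. The cohomology of a uniform group is the exterior algebra on its $H^1$ \cite{Laz}, \cite[Thm.~5.1.5]{SW}. The restriction $H^1(K(s,r))\to H^1(A_s)$ is surjective.

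Let $W\subset Z$ be a quasi-compact open subset stable under $A_s$. After scaling $\cC$, the rigid space $W/A_s$ is \'etale over $\BB$. It therefore carries the relations $\cR_n$.

\begin{lemma}\label{lem surj}
Fix a large $n$. For all large $r$ the following holds. If $W'\subset W$ is the inverse image of an $\cR_n$-saturated quasi-compact open subset of $W/A_s$, then $K(s,r)$ preserves $W'$, and $H^*_{K(s,r)}(W')\to H^*_{A_s}(W')$ is surjective.
\end{lemma}

\begin{proof}
Take $n'$ from Prop.~\ref{prop cont}. Consider the pairs $(g,x)$, with $g$ in the stabilizer of $W$, such that $x$ and $gx$ have $\cR_{n'}$-equivalent images. They form an open subset containing $A_s\times W$. As $W$ is quasi-compact, this subset contains $K(s,r)\times W$ for large $r$. Then $K(s,r)$ preserves $W'$, and the quotient map of $\Sigma'=W'/A_s$ factors as
$$\Sigma'\longrightarrow[W'/K(s,r)]\longrightarrow\Sigma'/\cR_{n'}.$$
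The composite is surjective on cohomology.
\end{proof}

\begin{lemma}\label{lem LH}
Let $K=K(s,r)$ and let $J$ be the kernel of $H^*(K)\to H^*(A_s)$, a nilpotent ideal. Let $\Pi$ be a bounded below complex of smooth $\Fp$-representations of $K$. If $H^*(K,\Pi)\to H^*(A_s,\Pi)$ is surjective, then its kernel is $J\cdot H^*(K,\Pi)$.
\end{lemma}

\begin{proof}
For any smooth representation $\rho$ of $K$, the cup product gives a quasi-isomorphism
$$R\Gamma(K,\Pi)\otimes^L_{R\Gamma(K,\Fp)}R\Gamma(K,\rho)\longrightarrow R\Gamma(K,\Pi\otimes\rho).$$
Indeed this is clear for $\rho=\Fp$, and any $\rho$ is obtained from $\Fp$ by extensions and filtered colimits. Take $\rho=\Ind_{A_s}^K\Fp$. Write $H^*(K)=\Lambda\otimes H^*(A_s)$, where $\Lambda$ is the exterior algebra on the degree one part of $J$. We get an Eilenberg--Moore spectral sequence
$$\Tor_j^\Lambda(H^*(K,\Pi),\Fp)\Longrightarrow H^*(A_s,\Pi).$$
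The total degree is the internal degree minus $j$. The differentials raise it by $1$ and lower $j$ by at least $2$. The hypothesis says that the edge map from the column $j=0$ is surjective. So nothing survives in the other columns.

Suppose $\Tor_1\neq0$, and let $i$ be its lowest total degree. A minimal resolution shows that all $\Tor_j$ with $j\geq1$ lie in total degrees $\geq i$. So the part of degree $i$ of $\Tor_1$ survives, which is absurd. Hence $\Tor_j=0$ for $j\geq1$, and the edge map is an isomorphism.
\end{proof}

\begin{proposition}\label{prop adm}
The representations $H^i(Y,\Fp)$ of $\tilde G$ are admissible.
\end{proposition}

\begin{proof}
We check the hypothesis of Lemma \ref{lem local} for $\tilde G$ acting on $Y$. Let $y$ be a maximal point and $W\supset\overline{\{y\}}$. After translation, $y\in Z$.

The group $A$ is an increasing union of compact open subgroups. So over a closed ball around $0$ containing the image of $y$ in its interior, the torsor $Z$ has a reduction $Z^0\ni y$ to a compact open subgroup $U^0\rtimes\nu(O_F^\times)$. The quotient of $Z^0$ by the pro-$p$ group $U^0\rtimes\nu(1+\varpi O_F)$ is a ball in $\cC_{F''}$, with $F''/F'$ finite.

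Choose $s$ so large that $A_s$ preserves $W$ and $Z^0$. The image of $y$ in $|\cC_{\Qp}|^h$ has a basis of neighbourhoods defined by finitely many inequalities $|g_j|\leq b_j$, $|g'_j|\geq b'_j$, which are strict at that point; here $g_j,g_j'$ are polynomials. The fibre of $|Z^0|^h$ over this point is a finite union of $A_s$-orbits. So for a small neighbourhood of this form, the inverse image in $Z^0$ has an open and closed $A_s$-stable part $W(0)$ with $y\in W(0)\subset W$. For small rational $\epsilon\geq0$, let $W(\epsilon)\subset W(0)$ be defined by
$$|g_j|\leq|p|^\epsilon b_j,\qquad|g_j'|\geq|p|^{-\epsilon}b_j'.$$
These subsets contain $\overline{\{y\}}$. Their images in $W(0)/A_s$ are $\cR_n$-saturated, for one $n$ independent of $\epsilon$.

For a compact group $K$ preserving all of them, let $(P_K)$ be the statement: $H^i_K(W(\epsilon))\to H^i_K(W(\epsilon'))$ has finite image for all $i$ and all $\epsilon<\epsilon'$. We can subdivide $[\epsilon,\epsilon']$ as finely as we wish, so $(*)$ is available for filtrations of any length.

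- $(P_{A_s})$ holds. Indeed $H^i_{A_s}(W(\epsilon))$ is a direct summand of the cohomology of an open subset of $\cC_{F''}$, with coefficients in a fixed local system whose monodromy is a $p$-group. This local system is an iterated extension of copies of $\Fp$. Apply Prop.~\ref{prop fin} and $(*)$.

- $(P_{K(s,r)})$ holds for large $r$. By Lemmas \ref{lem surj} and \ref{lem LH}, the quotient of $H^*_{K(s,r)}(W(\epsilon))$ by $J$ is $H^*_{A_s}(W(\epsilon))$. Apply $(*)$ to the $J$-adic filtration.

- $(P_K)$ holds for every open $K\subset K(s,r)$. Use Shapiro's lemma, and apply $(*)$ to a composition series of $\Fp[K(s,r)/K]$.

So Lemma \ref{lem local} applies, and the pair $Y\Subset Y$ is finite. Given $i$, the groups $H^j_K(Y)$ for $j\leq i$ are thus finite for a small uniform $K$. Suppose by induction that $H^j(Y)$ is admissible for $j<i$. Then its $K$-cohomology is finite, and the Hochschild--Serre spectral sequence shows that $H^i(Y)^K$ is finite. As $K$ is pro-$p$, $H^i(Y)$ is admissible.
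\end{proof}

\section{Gelfand--Kirillov dimension}\label{S GK}

Let $K\subset\tilde G$ be uniform and open, and put $\Omega=\Fp[[K]]$. The grade of a finitely generated $\Omega$-module $E$ is the least $j$ with $\Ext^j_\Omega(E,\Omega)\neq0$. The Gelfand--Kirillov dimension of an admissible representation $\pi$ is $\dim K$ minus the grade of its dual.

\begin{fact}\label{fact GK}
- a) $\Omega$ is Auslander regular. In particular it has finite global dimension, and every subquotient of $\Ext^j_\Omega(E,\Omega)$ has grade at least $j$ \cite{Ven}.

- b) If $\pi\neq0$ has Gelfand--Kirillov dimension $\delta$, then $\dim\pi^{K^{p^n}}$ is bounded above and below by constant multiples of $p^{n\delta}$ \cite{EP}.
\end{fact}

By b), if $O_F^\times$ acts on $\pi$ by a character, the dimensions for $G$ and for $G\times O_F^\times$ agree. With Cor.~\ref{cor van} and Prop.~\ref{prop adm}, the next result completes the proof of Thm.~\ref{thm adm}.

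\begin{proposition}
The Gelfand--Kirillov dimension of $H^i(Y,\Fp)$ is at most $\dim A+i$.
\end{proposition}

\begin{proof}
Put $\delta=\dim\tilde G-\dim A$. We claim that for every quasi-compact open $W\subset Y$ and every $j<\delta$, the inverse system $(H^j_{K'}(W))_{K'}$ under corestriction is essentially zero. By Mayer--Vietoris we may suppose $W\subset Z$.

Take $s$ large, then $r$ large, and put $K_1=K(s,r)$, $K_2=K(s,r+1)$. Such groups $K_1$ form a basis of neighbourhoods of $1$. The restriction $H^1(K_1)\to H^1(K_2)$ has rank $\dim A$. So restriction vanishes in degrees $>\dim A$. By Poincar\'e duality, corestriction $H^j(K_2)\to H^j(K_1)$ vanishes for $j<\delta$. By Lemmas \ref{lem surj} and \ref{lem LH}, the $H^*(K_2)$-module $H^*_{K_2}(W)$ is generated by classes restricted from $K_1$. The projection formula gives the claim.

Let $E_\bullet$ be the dual of $R\Gamma(Y)$. It is a perfect complex of $\Omega$-modules, with $H_i(E_\bullet)$ dual to $H^i(Y)$. We have
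$$E^j:=\Ext^j_\Omega(E_\bullet,\Omega)=\varprojlim_{K'}H^j_{K'}(Y)=0\qquad\text{for }j<\delta.$$
By biduality, $H_i(E_\bullet)$ has a finite filtration by subquotients of the modules $\Ext^{j-i}_\Omega(E^j,\Omega)$. Its grade is at least $\delta-i$, by Fact \ref{fact GK} a).
\end{proof}

\section{Derived ordinary parts}\label{S ord}

Let $\mathbf N$ be a unipotent $F$-group, and write $N$ as an increasing union of compact open subgroups $N_n$. For a bounded below complex $\Pi$ of smooth representations of $N$, put
$$\cH^i(N,\Pi)=\varinjlim_nH^i(N_n,\Pi),$$
the limit being taken along corestrictions. This cohomological functor commutes with filtered colimits of representations. It has a Hochschild--Serre spectral sequence for normal algebraic subgroups. On the trivial representation it is one-dimensional and concentrated in degree $f\dim\mathbf N$. In what follows, a \emph{twist} is a twist by a character with values in $\Fp^\times$.

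\begin{fact}\label{fact Heyer}
Let $Q=MN$ and $Q'=M'N'$ be parabolic subgroups of $G$, with $M,M'\supset T$.

- a) Up to a twist and a shift by $f\dim\mathbf N$, the $\cH^i(N,-)$ are the cohomology of the left adjoint of derived parabolic induction. They send admissible representations of $G$ to admissible representations of $M$ \cite{Heyer1}.

- b) $\cH^i(N,\Ind_{Q'}^G\sigma)$ has a finite filtration by subquotients of representations
$$\Ind_{M\cap wQ'w^{-1}}^M\big(\text{a twist of }\cH^j(N\cap wM'w^{-1},{}^w\sigma)\big),$$
with $w$ in the Weyl group \cite{Heyer2}.

- c) If $Q'$ is opposite to $Q$ and $\sigma$ is admissible, then $\cH^0(N,\Ind_{Q'}^G\sigma)\simeq\sigma$ \cite[\S4.3]{Em}.
\end{fact}

From now on $\alpha$ is as in Thm.~\ref{thm main}. We choose a simple root $\beta$: if the rank $\ell$ is $1$ then $\beta=\alpha$, and otherwise $\beta$ is given below. Let $\mathbf Q^\pm=\mathbf M\mathbf N^\pm$ be the standard maximal parabolic subgroup attached to $\beta$ and its opposite.

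For $\ell\geq2$, the derived group $\mathbf M^{\rm der}$ is almost simple and simply connected. Up to a diagram automorphism, $(\mathbf M^{\rm der},\alpha)$ is again in the table of the introduction, with $C_1=A_1$. Let $Y_M$ and $m'$ be the analogues of $Y$ and $m$ for it, and put $b=\dim(\mathbf N^-\cap\mathbf L)$. For $\ell=1$, put $Y_M=\Spd F_\infty$.
$$\begin{array}{c|ccccccccc}
\text{type}&A_\ell&B_\ell&C_\ell&D_\ell&E_6&E_7&E_8&F_4&G_2\\ \hline
\beta&\alpha_\ell&\alpha_\ell&\alpha_1&\alpha_\ell&\alpha_2&\alpha_2&\alpha_2&\alpha_4&\alpha_1\\
\mathbf M^{\rm der}&A_{\ell-1}&A_{\ell-1}&C_{\ell-1}&A_{\ell-1}&A_5&A_6&A_7&B_3&A_1\\
m'&\ell-1&\ell-1&\ell-1&\ell-1&5&6&7&4&1\\
b&\ell-1&\binom\ell2&\ell-1&\binom{\ell-1}2&10&21&42&5&1
\end{array}$$
In every case $b\geq m'$ and $m\geq2$. Hence
\begin{equation}\label{eq ineq}
fb+2(m-m')\geq2m>m+1\qquad\text{if }f\geq2,\ \ell\geq2.
\end{equation}

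Let $\mu$ be a cocharacter of the centre of $\mathbf M$ with $\langle\beta,\mu\rangle>0$, and put $z=\mu(\varpi)$. Write $V=\bigoplus V^{(j)}$ for the weight decomposition under $\mu$. The largest weight is $j_0=\langle\omega,\mu\rangle>0$; let $j_1<0$ be the smallest. We assume
\begin{equation}\label{eq gen}
a^j\notin\Fp\qquad\text{for }0<j\leq j_0-j_1,
\end{equation}
which excludes finitely many $a$.

Let $\cF^i_\pm(\Pi)$ be the localization of $\cH^i(N^\pm,\Pi)$ obtained by inverting the polynomials in $z$ with no root in $a^{j_0}\Fp^\times$. These are cohomological functors. When $z$ acts locally finitely, for instance on an admissible representation of $M$, the localization is the sum of the generalized eigenspaces for the eigenvalues in $a^{j_0}\Fp^\times$.

\begin{definition}
For $\ell\geq2$, a representation of $M$ is \emph{negligible} if its restriction to $M^{\rm der}$ has no irreducible admissible supersingular subquotient. For $\ell=1$, negligible means zero.
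\end{definition}

This class is stable under subquotients, extensions and filtered colimits. A representation induced from an admissible representation $\sigma$ of a proper Levi subgroup $M_1$ of $M$ is negligible. Indeed $\sigma$ has an exhaustive well-ordered filtration with irreducible admissible quotients. These are admissible of finite length on $M_1\cap M^{\rm der}$, and supersingular means supercuspidal.

\begin{proposition}\label{prop ord}
Let $\Pi=R\Gamma(Y,\cL_a)$, and assume \eqref{eq gen}.

{\rm(i)} $\cF^i_+(\Pi)$ is a twist of $H^{i-f\dim\mathbf N^+}(Y_M,\cL_a)$.

{\rm(ii)} If $F\neq\Qp$, then $\cF^i_+(\Pi)$ and $\cF^i_-(\Pi)$ are negligible for $i\leq m+1$.
\end{proposition}

\begin{proof}
\emph{Step 1: strata.} Let $Y^{(j)}\subset Y$ be the closed subset of sections with values in $V^{(j)}$. Let $Y_j^+$ (resp.\ $Y_j^-$) be the locus where the lowest (resp.\ highest) non-zero component of $x$ has weight $j$. These loci are locally closed and $Q^\pm$-stable, and they come from $|Y|^h$. Taking that component defines an $N^\pm$-invariant map $\mathrm{pr}:Y^\pm_j\to Y^{(j)}$. Let $R\Gamma_c$ denote cohomology with supports compact in the Hausdorff quotient. Then $\Pi$ is an iterated extension of the complexes $R\Gamma_c(Y_j^\pm,\cL_a)$.

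Fix a sign and write $N=N^\pm$. For a geometric point $y$ of $Y^{(j)}$ of rank one, put
$$E^i(y)=\cH^i\big(N,R\Gamma_c(\mathrm{pr}^{-1}(y),\Fp)\big).$$
Consider the Leray spectral sequence of $[Y_j^\pm/N_n]\to|Y^{(j)}|^h$ and the Hochschild--Serre spectral sequences of its stalks, and take the limit over $n$. They compute $\cH^*(N,R\Gamma_c(Y_j^\pm,\cL_a))$ from the groups $E^i(y)\otimes\cL_a$, by Galois cohomology followed by compactly supported sheaf cohomology. Neither operation lowers degrees. The same holds over any open or closed subset of $|Y^{(j)}|^h$.

\smallskip
\emph{Step 2: fibres.} The point $y$ lies in a chart $wZ$ with $wv_0\in V^{(j)}$. Put $\mathbf U_w=w\mathbf Uw^{-1}$ and $\cC_w=w\cC$. The map $u\mapsto uwv_0$ is a closed immersion of $\mathbf U_w$, compatible with the action of $\mu$ up to scalars. So in this chart, $Y^\pm_j$ is defined by $u\in\mathbf U_w\cap\mathbf Q^\pm$ and $Y^{(j)}$ by $u\in\mathbf U_w\cap\mathbf M$, and $\mathrm{pr}$ is induced by $\mathbf Q^\pm\to\mathbf M$.

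By Prop.~\ref{prop chart}, $\mathrm{pr}^{-1}(y)$ is a torsor under $N'=U_w\cap N$ over an algebraic variety $\cC_y$. This variety is the fibre over $c(y)$ of the linear projection $\cC_w\cap\Lie\mathbf Q^\pm\to\cC_w\cap\Lie\mathbf M$. The map $\mathrm{pr}^{-1}(y)/N'_n\to\cC_y$ is \'etale with fibres $N'/N'_n$, and $\varinjlim\Fp[N'/N'_n]=\Fp$. Therefore
$$\cH^i\big(N',R\Gamma_c(\mathrm{pr}^{-1}(y),\Fp)\big)=H^i_c(\cC_y,\Fp).$$
This is a finite group, equal to its algebraic counterpart \cite[\S7.1]{Ber1}.

Join $N'$ to $N$ by a chain of $T$-stable subgroups, each normal in the next with quotient $F$. Each quotient is $p$-divisible, so it acts trivially on a finite $\Fp$-vector space on which its action is smooth. By Hochschild--Serre we get, up to a twist,
\begin{equation}\label{eq fibre}
E^i(y)=H_c^{i-f\dim(\mathbf N/\mathbf N')}(\cC_y,\Fp).
\end{equation}

\smallskip
\emph{Step 3: eigenvalues.} The element $(z,\varpi^{-j})$ of $G\times F^\times$ acts trivially on $Y^{(j)}$. It acts on $\cC_y$ through the connected group $\mu(\mathbb G_m)$, hence trivially on $H^*_c(\cC_y,\Fp)$. So its $(p-1)$-th power acts trivially on $E^i(y)$. As $\varpi\in F^\times$ acts by $a$, a power of $z^{p-1}-a^{j(p-1)}$ kills $\cH^i(N,R\Gamma_c(Y_j^\pm,\cL_a))$. By \eqref{eq gen}, only $j=j_0$ contributes to $\cF^i_\pm(\Pi)$.

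The space $V^{(j_0)}$ is the irreducible representation of $\mathbf M$ of highest weight $\omega$, and $\cV\cap V^{(j_0)}$ is its highest weight cone. So $Y^+_{j_0}=Y^{(j_0)}=Y_M$, and $N^+$ acts trivially on it. This gives (i).

\smallskip
\emph{Step 4: proof of {\rm(ii)} for $\ell=1$.} Here $m=1$. Since $a\notin\Fp$ and $F_\infty/F$ is totally ramified, no twist of $\cL_a$ has a non-zero section over $F_\infty$. By (i), $\cF^i_+(\Pi)=0$ for $i\leq f$. For the sign $-$, the variety $\cC_y$ is an affine line and $N'=N$. So $\cF^i_-(\Pi)=0$ for $i\leq2$.

\smallskip
\emph{Step 5: proof of {\rm(ii)} for $\ell\geq2$.} Take the sign $-$ and $j=j_0$. Translating by the Weyl group of $\mathbf M$, we may suppose $w=1$. Then $\dim(\mathbf N/\mathbf N')=b$. Let $Y^{\rm deg}\subset Y_M$ be the closed subset of points $tv$, with $t\in\Spd F_\infty$ and $v\in Mv_0$. In the charts it is the locus $c=0$.

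If $y\notin Y^{\rm deg}$, then $c(y)$ is a non-zero highest weight vector in the top $\mu$-weight space of $\mathfrak u_1$. By the Bruhat decomposition of $\mathbf L$, the fibre $\cC_y$ is an orbit of $\mathbf N^-\cap\mathbf L$. It is thus an affine space of dimension $m-m'$. By \eqref{eq fibre}, $E^i(y)$ is concentrated in degree $fb+2(m-m')$. By Step 1 and \eqref{eq ineq}, the complement of $Y^{\rm deg}$ contributes nothing in degrees $\leq m+1$.

We have $Y^{\rm deg}=M\times^{M\cap P}\Spd F_\infty$. So its contribution in a given degree is $\Ind_{M\cap P}^M\rho$, where $\rho$ has a finite filtration by subquotients of the groups $H^*(F_\infty,E^*(y)\otimes\cL_a)$. For $g\in M\cap P$, the element $(g,\omega(g)^{-1})$ acts trivially on $\Spd F_\infty$, and acts on the finite groups $E^i(y)$. The action of $F^\times$ is locally finite, since $\varpi$ is a scalar. Hence $M\cap P$ acts locally finitely on these subquotients. A finite-dimensional smooth representation of $M\cap P$ is trivial on the root subgroups. So the irreducible subquotients of $\rho$ are characters. As $M\cap P\neq M$, the contribution is negligible. This settles the sign $-$.

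For the sign $+$, note that $\cC_y$ lies in a translate of $\Lie(\mathbf U\cap\mathbf N^-)$. So $\dim\mathbf N^+=b+\dim(\mathbf U\cap\mathbf N^-)\geq b+m-m'$. By \eqref{eq ineq} we get $f\dim\mathbf N^+>m+1$, and we apply (i).
\end{proof}

\section{Supersingular subquotients}

This section proves Thm.~\ref{thm main}. Since the Dynkin diagram of $\mathbf G$ is connected and $\mathbf G$ is simply connected, the classification reads as follows.

\begin{fact}\label{fact class}\cite{AHHV}
An irreducible admissible representation of $G$ which is not supersingular is either a generalized Steinberg representation (possibly trivial), or induced from an irreducible admissible representation of the Levi subgroup of a maximal parabolic subgroup.
\end{fact}

Assume \eqref{eq gen}. We call an irreducible admissible representation $\tau$ of $G$ \emph{visible} if some $\cF^i_+(\tau)$ or $\cF^i_-(\tau)$ is not negligible.

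\begin{lemma}\label{lem vis}
If $\tau$ is visible and not supersingular, then $\cF^0_+(\tau)$ or $\cF^0_-(\tau)$ is not negligible.
\end{lemma}

\begin{proof}
A generalized Steinberg representation has a finite resolution by sums of representations $\Ind_{Q'}^G1$. By Fact \ref{fact Heyer} b), the eigenvalues of $z$ on its $\cH^i(N^\pm,-)$ lie in $\Fp^\times$. As $a^{j_0}\notin\Fp$, it is not visible.

So $\tau=\Ind_{Q'}^G\sigma'$ with $Q'$ maximal. In Fact \ref{fact Heyer} b), the terms with $M\not\subset wQ'w^{-1}$ are negligible. For the other terms, $wQ'w^{-1}$ is $Q^+$ or $Q^-$, and the term is a twist of $\sigma={}^w\sigma'$. Since $\tau$ is visible, for one such $w$ the representation $\sigma$ is not negligible and $z$ acts on it by an element of $a^{j_0}\Fp^\times$. Then $\tau\simeq\Ind_{Q^\mp}^G\sigma$ for one choice of sign, and $\cF^0_\pm(\tau)\simeq\sigma$ by Fact \ref{fact Heyer} c).
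\end{proof}

\begin{proposition}\label{prop main}
Assume $F\neq\Qp$. For all but finitely many $a$, some $H^i(Y,\cL_a)$ has a visible supersingular irreducible subquotient.
\end{proposition}

\begin{proof}
We use induction on $\ell$. Put $\Pi=R\Gamma(Y,\cL_a)$. By Thm.~\ref{thm adm}, each subquotient of $H^i(\Pi)$ has an exhaustive well-ordered filtration, stable under $G\times O_F^\times$, with irreducible admissible quotients. If none of these is visible, all the functors $\cF^j_\pm$ take negligible values on that subquotient.

First, some $H^j(Y_M,\cL_a)$ is not negligible. For $\ell\geq2$ this is the induction hypothesis. For $\ell=1$, Tate's Euler characteristic formula gives $H^1(F,\cL_a)\neq0$. This group injects into $H^1(F_\infty,\cL_a)$, because $H^0(F_\infty,\cL_a)=0$. By Prop.~\ref{prop ord} (i), it follows that some $H^i(\Pi)$ has a visible subquotient. Take $i$ minimal. By Cor.~\ref{cor van}, $i\leq m+1$.

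Let $\pi_0\subset H^i(\Pi)$ be the largest subrepresentation of $G\times O_F^\times$ without visible subquotient. Let $\tau$ be an irreducible subrepresentation of $H^i(\Pi)/\pi_0$. It is visible, by the maximality of $\pi_0$. The functors $\cF^j_\pm$ take negligible values on $\pi_0$ and on the $H^{i'}(\Pi)$ for $i'<i$. Hence, modulo negligible representations,
$$\cF^0_\pm(\tau)\subset\cF^0_\pm(H^i(\Pi)/\pi_0)\simeq\cF^0_\pm(H^i(\Pi))\simeq\cF^i_\pm(\Pi).$$
By Prop.~\ref{prop ord} (ii), the right side is negligible for both signs. By Lemma \ref{lem vis}, $\tau$ is supersingular.
\end{proof}

Let $\tau_a$ be given by Prop.~\ref{prop main}. Then $z$ has an eigenvalue in $a^{j_0}\Fp^\times$ on some $\cH^i(N^\pm,\tau_a)$. For a fixed admissible $\tau$, the representations $\cH^i(N^\pm,\tau)$ are admissible and almost all zero. So the central element $z$ has only finitely many eigenvalues on them. Hence $\tau\simeq\tau_a$ for only finitely many $a$, and Thm.~\ref{thm main} is proved. \qed

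\end{document}
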